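\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\runinhead}[1]{\leavevmode\par\smallskip\noindent{\small\scshape #1}\enspace}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Okamoto--Sakajo--Wunsch Blowup Below the De Gregorio Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
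We prove finite-time blowup for the equation $\p_t\omega+a\,u\,\p_x\omega=\omega\,\p_xu$, $\p_xu=H\omega$, on the circle, for every $0<a<1$. No symmetry or sign condition is needed: every smooth mean-zero datum with simple zeros blows up, and the lifespan has an explicit upper bound. The range of $a$ is sharp. For every $a\ge1$, which includes De Gregorio's equation, mean-zero Lipschitz data of any size generate global solutions, provided that $H\omega_0$ is positive at only one zero of $\omega_0$. This covers all data with exactly two zeros. For $C^{0,\alpha}$ data of this type the threshold is $a\alpha=1$, and the endpoint is regular. The proofs attach a Lagrangian clock to each particle. The nonlocal term in the Riccati law for the strain has a sign, which makes every clock convex in time and limits the total vorticity that one particle can experience. Global regularity for data with several separated expanding zeros remains open.
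\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Vortex stretching can create singularities in an ideal fluid, and advection can prevent them. The standard one-dimensional model of this competition is the Okamoto--Sakajo--Wunsch (OSW) equation \cite{OSW}, also called the generalized Constantin--Lax--Majda equation. On $\T=\R/2\pi\mathbb Z$ it reads
\begin{subequations}\label{eq:osw}
\begin{alignat}{2}
\p_t\omega+a\,u\,\p_x\omega&=\omega\,\p_xu &&\quad\text{in }\T\times(0,T),\label{eq:osw-a}\\
\p_xu&=H\omega &&\quad\text{in }\T\times(0,T),\\
\omega(\cdot,0)&=\omega_0. &&
\end{alignat}
\end{subequations}
Here $H$ is the Hilbert transform and $a\in\R$ measures the strength of advection. Throughout the paper $\omega$ and $u$ have mean zero, so that $\omega=-H\p_xu$. As for the Euler equations \cite{BKM}, a finite lifespan $T^*$ forces $\int_0^{T^*}\|\omega(\cdot,t)\|_{L^\infty}\ud t=\infty$.

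\subsection{Advection against stretching}
The case $a=0$ is the Constantin--Lax--Majda model \cite{CLM}, whose solutions are explicit and become singular. For $a<0$ advection assists the singularity; see Castro--C\'ordoba \cite{CC} and \cite{BKP,PW}. For $a>0$ it opposes the singularity. The value $a=1$ is De Gregorio's model \cite{DG}, in which $\omega$ is transported as a vector field, like three-dimensional vorticity.

On numerical grounds, Okamoto, Sakajo and Wunsch proposed that a critical value $a_c\le1$ separates blowup from global regularity for smooth periodic solutions. Later computations \cite{LSS} point to $a_c=1$. This raises two problems: to prove blowup for all $a<1$, and to prove regularity for $a\ge1$.

\subsection{The $C^{1,\frac13}$ threshold for Euler}
Axisymmetric Euler flow without swirl has a threshold of the same kind. Velocities in $C^{1,\alpha}$ can blow up when $\alpha<\frac13$ \cite{Shk,Chen26,SWZZ}, while $\alpha=\frac13$ is regular \cite{SWZ}. Shkoller \cite{Shk} explains this exponent through a Lagrangian clock, a Jacobian at a stagnation point that is driven to zero by the strain. The strain obeys a Riccati law with a nonlocal term. It is weakened because the particles that generate it come from ever closer to the zero set of the initial vorticity. We carry this point of view over to \eqref{eq:osw}. No result of \cite{Shk} is used in our proofs.

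\subsection{Rigorous results for $a>0$}
On the line, self-similar singularities were constructed for small $a$ by Elgindi--Jeong \cite{EJ} (see also \cite{EGM}), near $a=\frac12$ in \cite{Chen20}, for $a=1$ by Chen--Hou--Huang \cite{CHH}, and for all $a\le1$ by Huang--Qin--Wang--Wei \cite{HQWW}. When $a$ is near $1$ these solutions spread to spatial infinity, so they have no periodic counterpart. H\"older continuous singularities were obtained for small $a\alpha$ in \cite{EJ}; see also \cite{Zheng}.

On the circle, smooth singularities are known for small $a$ \cite{CHH}, from explicit solutions at $a=\frac12$ \cite{SLSA}, and near $\sin x$ for $a$ slightly below $1$ \cite{Chen21}. For $a=1$, global regularity is known near the steady state $\sin x$ \cite{JSS,LLR} and for nonnegative vorticity \cite{LLR}. Chen \cite{Chen21} treats $a$ slightly above $1$ near $\sin x$.

The closest result to ours is Chen's theorem \cite{ChenDG} for $a=1$. It gives global regularity for large data that are odd, have one sign on a half period, and vanish at least linearly. In the same symmetry class he constructs $C^{0,\alpha}$ singularities for each $\alpha<1$. For the forced equation, see \cite{CFM}.

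\subsection{The gap on the circle}
To our knowledge, all previous periodic singularities with $a>0$ come from special data, and they do not cover the interval $0<a<1$. For $a\ge1$, the known global results for large sign-changing data require symmetry.

We solve the first of the two problems above, for an open and dense set of data. We solve the second for a class of large data without symmetry, which contains an open set. We do not prove the full regularity conjecture for De Gregorio's equation.

\subsection{Key ideas}

\runinhead{(i) One clock for each particle.} In \cite{Shk} the clock sits at a stagnation point fixed by symmetry. Without symmetry we need a clock $J(X,t)$ for every label $X$. It is driven by the strain $W(X,t)$ along the trajectory through $\dot J=-\frac12WJ$, and it multiplies the vorticity by $J^{-2}$.

\runinhead{(ii) The nonlocal Riccati term has a sign.} Along trajectories,
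\[
\dot W=\tfrac12(W^2-\omega^2)-aF,\qquad F\ge0 .
\]
The term $F$ plays the role of the pressure Hessian. Its positivity is due to Bauer--Kolev--Preston \cite{BKP}, who derived the resulting Ermakov--Pinney equation for $a=-\frac12$. Preston \cite{Preston} interprets such equations as motion under a central force. For $a>0$ the force is repulsive and $J$ is convex in time. We deduce that only a zero of $\omega_0$ can become singular.

\runinhead{(iii) Each particle has a finite supply of vorticity.} A repelled particle turns through an angle less than $\pi$. For \eqref{eq:osw} this says that $\int|\omega|\ud t\le2\pi$ along every trajectory. On the other hand, the particles must keep covering the circle, and this requires a persistent amount of vorticity. When $a\le1$ and $|\omega_0|^{-a}$ is integrable, the supply runs out in finite time.

\runinhead{(iv) A monotone moment at the minimum of the primitive.} For regularity we estimate a singular moment of $\omega$ about a zero. Moments of this type were used for odd data by Chen \cite{ChenDG}, and the Mellin method for them goes back to C\'ordoba--C\'ordoba--Fontelos \cite{CCF}. Our observation is that oddness can be replaced by the condition that the zero minimize the primitive of $-\omega$. Convexity of the clocks propagates this condition. At the endpoint $a\alpha=1$ we optimize the exponent of the weight, in the manner of Yudovich \cite{Yud}.

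\subsection{Main results}
We write $\phi$ for the flow of $au$, and $T^*$ for the lifespan in Proposition~\ref{prop:lwp}.

\begin{definition}
A point $X\in\T$ is an \emph{expanding zero} of $\omega_0$ if $\omega_0(X)=0$ and $H\omega_0(X)>0$.
\end{definition}

Every nonzero mean-zero datum has an expanding zero, by Lemma~\ref{lem:min}.

\begin{theorem}[Blowup for all $0<a<1$]\label{thm:blowup}
Let $0<a\le1$, and let $\omega_0$ be H\"older continuous with mean zero and $|\omega_0|^{-a}\in L^1(\T)$. Then
\begin{equation}\label{eq:lifespan}
T^*\le2\pi\Big(\frac1{2\pi}\int_\T|\omega_0|^{-a}\ud X\Big)^{1/a}.
\end{equation}
Moreover, $\int_0^{T^*}\|\omega(\cdot,t)\|_{L^\infty}\ud t=\infty$, and there is an expanding zero $X_0$ of $\omega_0$ such that
\[
\p_xu(\phi(X_0,t),t)\ge\frac2{T^*-t}\qquad\text{for }0\le t<T^*.
\]
In particular, if $0<a<1$, every mean-zero $C^1$ datum with only simple zeros blows up. These data are open and dense among mean-zero $C^k$ functions, for $1\le k\le\infty$.
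\end{theorem}

The second theorem shows that the range $a<1$ cannot be enlarged for these data.

\begin{theorem}[Global regularity at and above the threshold]\label{thm:global}
Let $0<\alpha\le1$ and $a\alpha\ge1$. Let $\omega_0\in C^{0,\alpha}(\T)$ have mean zero, and suppose that
\begin{equation}\label{eq:H}
\text{all expanding zeros of $\omega_0$ lie in one connected component of $\{\omega_0=0\}$.}
\end{equation}
Then $T^*=\infty$. In particular, for every $a\ge1$, each smooth mean-zero datum with exactly two zeros generates a global smooth solution.
\end{theorem}

Condition \eqref{eq:H} restricts neither the size of $\omega_0$ nor the number of its sign changes. For instance, one may add to $-\sin x$ any mean-zero perturbation that is supported near $\pi$ and small in $C^{0,1/2}$. The condition holds on a $C^1$ neighborhood of any datum with exactly two zeros, both simple. For $a>1$, the H\"older exponent in Theorem~\ref{thm:global} is optimal as well.

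\begin{theorem}[Blowup from a cusp]\label{thm:cusp}
Let $a,\alpha>0$ with $a\alpha<1$. Let $\omega_0$ be H\"older continuous and odd, with $\omega_0\le0$ on $(0,\pi)$ and $|\omega_0(X)|\ge c_0X^\alpha$ on $(0,\frac\pi2]$ for some $c_0>0$. Then $T^*<\infty$.
\end{theorem}

\begin{corollary}[The sharp threshold]\label{cor:sharp}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\omega_0$ be smooth with mean zero and simple zeros, only one of which is expanding. For $a\in\R$, the solution is global if and only if $a\ge1$.
\item[(b)] Let $\omega_0=-\sgn(\sin x)|\sin x|^\alpha$ with $0<\alpha\le1$. For $a>0$, the solution is global if and only if $a\alpha\ge1$.
\end{enumerate}
\end{corollary}

\subsection{Drift and the clock}\label{subsec:drift}
The following heuristic, modeled on \cite{Shk}, explains the threshold. Near an expanding zero at the origin, the flow is approximately $X\mapsto J^{-2a}X$. The region at unit distance from the zero is therefore supplied by labels $|X|\approx J^{2a}$. If $|\omega_0|\approx|X|^\alpha$, these labels start with vorticity $J^{2a\alpha}$, which is then amplified by $J^{-2}$. This suggests
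\[
W\approx J^{2a\alpha-2},\qquad \dot J\approx-J^{2a\alpha-1}.
\]
Such a clock reaches zero exactly when $a\alpha<1$. Smooth data with simple zeros have $\alpha=1$, so De Gregorio's equation is critical for them.

\section{The Periodic Setting}

\subsection{The primitive of the vorticity}
Our convention is $He^{ikx}=-i\sgn(k)e^{ikx}$. Since $\omega$ has mean zero, there is a periodic function $\Omega$, unique up to a constant, with $\p_x\Omega=-\omega$. For bounded $f\in C^{1,\alpha}(\R)$ we set
\begin{equation}\label{eq:Lambda}
\Lambda f(x)=\frac1{2\pi}\int_\R\frac{2f(x)-f(x+y)-f(x-y)}{y^2}\ud y .
\end{equation}
This operator has symbol $|k|$, so $\Lambda=H\p_x$. Viewing $\Omega$ as a periodic function on $\R$, we obtain
\begin{equation}\label{eq:strain}
\p_xu(x)=-\Lambda\Omega(x)=\frac1\pi\pv\int_\R\frac{\Omega(y)-\Omega(x)}{(y-x)^2}\ud y .
\end{equation}

\begin{lemma}\label{lem:min}
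Let $\omega\not\equiv0$ be H\"older continuous with mean zero. Every global minimum point of $\Omega$ is an expanding zero of $\omega$. At every global maximum point, $H\omega<0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:min}]
At a global extremum we have $\omega=0$, and the integrand in \eqref{eq:strain} has one sign and is not identically zero.
\end{proof}

\subsection{Local theory}
We use the standard local theory for \eqref{eq:osw}; see \cite{OSW,EJ}.

\begin{proposition}[Local existence and continuation]\label{prop:lwp}
Let $a\in\R$ and $0<\alpha<1$, and let $\omega_0\in C^{0,\alpha}(\T)$ have mean zero. There is a unique maximal solution
\[
\omega\in C(\T\times[0,T^*))\cap L^\infty_{\rm loc}([0,T^*);C^{0,\alpha}(\T)).
\]
If $T^*<\infty$, then $\int_0^{T^*}\|\omega(\cdot,t)\|_{L^\infty}\ud t=\infty$. If $\omega_0$ is smooth, so is the solution on $[0,T^*)$.
\end{proposition}

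The continuation criterion comes from the estimates
\[
\tfrac{\ud}{\ud t}\|\omega\|_{C^{0,\alpha}}\lesssim(\|H\omega\|_{L^\infty}+\|\omega\|_{L^\infty})\|\omega\|_{C^{0,\alpha}},
\qquad
\|H\omega\|_{L^\infty}\lesssim1+\|\omega\|_{L^\infty}\log(e+\|\omega\|_{C^{0,\alpha}}).
\]
It shows that $T^*$ does not depend on $\alpha$. A Lipschitz datum thus has one solution, which lies in $C^{0,\alpha}$ for all $\alpha<1$. The mean of $\omega$ is conserved because $\int_\T\omega H\omega\ud x=0$. By interpolation, $\omega$ and $\p_xu$ are continuous in time with values in $C^{0,\gamma}$ for $\gamma<\alpha$.

\section{Lagrangian Variables and the Riccati Law}

\subsection{The clock and its driver}
The flow map is defined by
\[
\p_t\phi(X,t)=a\,u(\phi(X,t),t),\qquad\phi(X,0)=X .
\]
It is a $C^1$ diffeomorphism of $\T$ for each $t<T^*$. We set
\begin{equation}\label{eq:clock}
W(X,t)=\p_xu(\phi(X,t),t),\qquad J(X,t)=\exp\Big(-\frac12\int_0^tW(X,s)\ud s\Big),
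\end{equation}
and denote $\p_t$ at fixed $X$ by a dot. Integration along trajectories gives
\begin{equation}\label{eq:transport}
\omega(\phi(X,t),t)=J(X,t)^{-2}\omega_0(X),\qquad\p_X\phi(X,t)=J(X,t)^{-2a}.
\end{equation}
In particular, the zeros and the sign of $\omega$ are carried by the flow.

\subsection{The sign of the nonlocal term}
We write $u=\operatorname{Re}U$ with $U=\sum_{k\ge1}c_ke^{ikx}$, and define
\begin{equation}\label{eq:F}
F(x)=\frac12\sum_{n\ge1}(2n-1)\Big|\sum_{k\ge n}c_ke^{ikx}\Big|^2\ge0 .
\end{equation}
If $\omega\in C^{0,\gamma}$, then $U\in C^{1,\gamma}$. The Jackson--Lebesgue estimate for Fourier partial sums bounds the inner sum by $Cn^{-1-\gamma}\log(n+1)\|\omega\|_{C^{0,\gamma}}$. Hence $\omega\mapsto F$ is a continuous quadratic map from $C^{0,\gamma}$ to $C(\T)$.

The next identity is a version of the one in \cite{BKP}. We include a proof because we need it at H\"older regularity.

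\begin{lemma}[Riccati law]\label{lem:riccati}
Let $a\in\R$. For each $X$, the function $W(X,\cdot)$ is $C^1$ on $[0,T^*)$, and
\begin{equation}\label{eq:riccati}
\dot W=\tfrac12\big(W^2-(\omega\circ\phi)^2\big)-a\,F\circ\phi .
\end{equation}
Consequently,
\begin{equation}\label{eq:ermakov}
\ddot J=\frac a2\,(F\circ\phi)\,J+\frac{\omega_0^2}{4J^3}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:riccati}]
\runinhead{Step 1: Trigonometric polynomials.}
Let $P_+$ be the projection onto positive frequencies and $P_{\le0}=I-P_+$. We set
\[
\zeta=\p_xU=\p_xu-i\omega=-2iP_+\omega,\qquad\text{so that}\qquad\omega=\tfrac i2(\zeta-\bar\zeta).
\]
Since $\omega\,\p_xu=\frac i4(\zeta^2-\bar\zeta^2)$ and $\zeta^2$ has only positive frequencies,
\[
-2iP_+(\omega\,\p_xu)=\tfrac12\zeta^2 .
\]
For the advection term, we use $u=\frac12(U+\bar U)$ to find
\begin{align*}
2iP_+(u\,\p_x\omega)+u\,\p_x\zeta
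&=P_{\le0}(u\,\p_x\zeta)+P_+(u\,\p_x\bar\zeta)\\
&=\tfrac12P_{\le0}(\bar U\,\p_x^2U)+\tfrac12P_+(U\,\p_x^2\bar U)\\
&=-\frac12\sum_{k,l\ge1}\min(k,l)^2c_k\bar c_l\,e^{i(k-l)x}=-F .
\end{align*}
The last equality follows from $\min(k,l)^2=\sum_{n\le\min(k,l)}(2n-1)$. Together these give
\begin{equation}\label{eq:bilinear}
-2iP_+\big(\omega\,\p_xu-a\,u\,\p_x\omega\big)+a\,u\,\p_x\zeta=\tfrac12\zeta^2-aF .
\end{equation}

\runinhead{Step 2: H\"older solutions.}
We interpret $u\,\p_xf$ as $\p_x(uf)-f\,\p_xu$. Then both sides of \eqref{eq:bilinear} are continuous maps from $\omega\in C^{0,\gamma}$ into distributions. Trigonometric polynomials approximate any $C^{0,\alpha}$ function in $C^{0,\gamma}$ for $\gamma<\alpha$, so \eqref{eq:bilinear} holds for the solution at each time. By \eqref{eq:osw-a},
\[
\p_t\zeta+a\,u\,\p_x\zeta=\tfrac12\zeta^2-aF
\]
in distributions. The velocity is $C^1$ in $x$, while $\zeta$ and the right side are continuous. The equation therefore holds along every trajectory, and its real part is \eqref{eq:riccati}. Finally, $\ddot J=(\frac14W^2-\frac12\dot W)J$, and \eqref{eq:transport} yields \eqref{eq:ermakov}.
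\end{proof}

\begin{remark}[The range $a\le0$]\label{rem:negative}
If $a\le0$, the clock at an expanding zero $X_0$ is concave by \eqref{eq:ermakov}. It starts at $1$ with slope $-\frac12H\omega_0(X_0)$, so $T^*\le2/H\omega_0(X_0)$. This is the known mechanism of \cite{CLM,CC,BKP,PW}. From now on we assume $a>0$.
\end{remark}

\section{Reduction to the Expanding Zeros}

\subsection{Convexity and the vorticity supply}

\begin{lemma}[Bounds along one trajectory]\label{lem:convex}
For each label $X$, the following hold on $[0,T^*)$.
\begin{enumerate}
\item[(a)] The clock $J(X,\cdot)$ is convex. If $W(X,t)>0$, then $W(X,s)>0$ for all $s\le t$.
\item[(b)] If $\omega_0(X)\ne0$, then $J(X,t)^{-2}\le1+\big(H\omega_0(X)/\omega_0(X)\big)^2$.
\item[(c)] $\displaystyle\int_0^{T^*}|\omega(\phi(X,t),t)|\ud t\le2\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
The right side of \eqref{eq:ermakov} is nonnegative, and $\dot J=-\frac12WJ$. This proves (a).

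For (b), equation \eqref{eq:ermakov} gives
\[
\frac{\ud}{\ud t}\Big(\dot J^2+\frac{\omega_0^2}{4J^2}\Big)=a\,(F\circ\phi)\,J\dot J .
\]
The quantity in parentheses starts at $\frac14\big((H\omega_0)^2+\omega_0^2\big)$ and does not increase while $\dot J\le0$. This proves the bound on that time interval. Afterwards $J$ is nondecreasing, by convexity.

For (c) we may assume $\omega_0(X)\ne0$. Let $A(t)=|\omega(\phi(X,t),t)|>0$, so that $\dot A=WA$. By \eqref{eq:riccati},
\[
\frac{\ud}{\ud t}\frac WA=\frac{\dot W-W^2}{A}\le-\frac A2\Big(1+\frac{W^2}{A^2}\Big).
\]
Thus $\frac{\ud}{\ud t}\arctan(W/A)\le-\frac12A$. Since the arctangent takes values in an interval of length $\pi$, integration proves (c).
\end{proof}

\subsection{Location of the singularity}

\begin{proposition}[Collapse of a clock]\label{prop:collapse}
If $T^*<\infty$, there is an expanding zero $X_0$ of $\omega_0$ such that
\[
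\lim_{t\uparrow T^*}J(X_0,t)=0,\qquad W(X_0,t)\ge\frac2{T^*-t}\quad\text{for }0\le t<T^*.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:collapse}]
\runinhead{Step 1: Labels whose clock does not collapse.}
By convexity, $J^*(X)=\lim_{t\uparrow T^*}J(X,t)$ exists in $[0,\infty]$. Suppose $J^*(X)>0$. We claim that there is $t_1<T^*$ with
\begin{equation}\label{eq:tangent}
J(X,t_1)+(t-t_1)\dot J(X,t_1)>0\qquad\text{for all }t\in[t_1,T^*].
\end{equation}
This is clear if $\dot J(X,t_1)\ge0$ for some $t_1$. Otherwise $\dot J(X,0)\le\dot J(X,t)<0$ for all $t$. Then $J(X,t_1)+(T^*-t_1)\dot J(X,t_1)\to J^*(X)$ as $t_1\uparrow T^*$, and the claim follows.

Both $J(\cdot,t_1)$ and $\dot J(\cdot,t_1)$ are continuous. So \eqref{eq:tangent} holds, with a uniform positive lower bound, for labels in a neighborhood $N$ of $X$. A convex function lies above its tangent lines, and $J$ is continuous and positive on $\T\times[0,t_1]$. Hence $\inf_{N\times[0,T^*)}J>0$.

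\runinhead{Step 2: A collapsing clock.}
If $J^*>0$ everywhere, compactness of $\T$ gives $\inf_{\T\times[0,T^*)}J>0$. Then $\omega$ is bounded by \eqref{eq:transport}, which contradicts Proposition~\ref{prop:lwp}. So $J^*(X_0)=0$ for some $X_0$, and $\omega_0(X_0)=0$ by Lemma~\ref{lem:convex}(b). Convexity now gives
\[
0\ge J(X_0,t)+(T^*-t)\dot J(X_0,t),
\]
which is the lower bound for $W$. At $t=0$ it shows that $H\omega_0(X_0)>0$.
\end{proof}

\section{Proof Strategy}

Blowup is proved in Section~\ref{sec:blowup} by two separate arguments. For Theorem~\ref{thm:blowup}, we integrate the bound of Lemma~\ref{lem:convex}(c) over all labels and compare it with the length of the circle. For Theorem~\ref{thm:cusp}, we turn the drift heuristic of Section~\ref{subsec:drift} into a differential inequality.

For Theorem~\ref{thm:global}, Proposition~\ref{prop:collapse} leaves only the clocks at the expanding zeros. We center coordinates at such a zero and study
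\[
Q_\beta=-\int_\R\omega(x)\,\frac{\sgn x}{|x|^{1+\beta}}\ud x .
\]
A purely linear strain would give $\dot Q_\beta=(1-a\beta)WQ_\beta$. Section~\ref{sec:weighted} shows that the remaining terms are nonpositive when the zero minimizes $\Omega$. In that situation periodicity also gives $W\le3Q_\beta$. Section~\ref{sec:global} combines these two facts.

\section{Blowup Below the Threshold}\label{sec:blowup}

\subsection{General data}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Fix $0<T<T^*$. By hypothesis, $\omega_0(X)\ne0$ for almost every $X$. For such $X$, Lemma~\ref{lem:convex}(c) and \eqref{eq:transport} give
\[
\frac1T\int_0^TJ(X,t)^{-2}\ud t\le\frac{2\pi}{T|\omega_0(X)|}.
\]
The function $s\mapsto s^a$ is concave because $a\le1$. By Jensen's inequality,
\[
\frac1T\int_0^T\p_X\phi(X,t)\ud t=\frac1T\int_0^TJ(X,t)^{-2a}\ud t\le\Big(\frac{2\pi}T\Big)^a|\omega_0(X)|^{-a}.
\]
We integrate in $X$. Since $\int_\T\p_X\phi\ud X=2\pi$ at every time,
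\[
2\pi\le\Big(\frac{2\pi}T\Big)^a\int_\T|\omega_0|^{-a}\ud X .
\]
This proves \eqref{eq:lifespan}. The description of the singularity follows from Propositions~\ref{prop:lwp} and~\ref{prop:collapse}.

A $C^1$ function with simple zeros has finitely many of them, and $|\omega_0|^{-a}$ is integrable near each when $a<1$. Having only simple zeros is an open condition in $C^1$. For density, let $f$ be smooth with mean zero. The function $f+s_1\cos x+s_2\sin x$ has a multiple zero at a given $x$ for exactly one pair $(s_1,s_2)$, which depends smoothly on $x$. These pairs form a null set in $\R^2$, so there are admissible pairs arbitrarily close to $0$.
\end{proof}

\subsection{Data with a cusp}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
\runinhead{Step 1: The drift.}
By uniqueness, $\omega$ and $u$ remain odd. Hence $\phi$ preserves $(0,\pi)$, and $\omega\le0$ there. For $x\in(0,\pi)$,
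\[
u(x,t)=\frac1\pi\int_0^\pi\log\frac{\sin\frac{x+y}2}{|\sin\frac{x-y}2|}\;|\omega(y,t)|\ud y .
\]
Since $\sin^2\frac{x+y}2-\sin^2\frac{x-y}2=\sin x\sin y$, the logarithm equals
\[
-\frac12\log\Big(1-\frac{\sin x\sin y}{\sin^2\frac{x+y}2}\Big)\ge\frac12\sin x\sin y .
\]
Therefore
\[
u(x,t)\ge m(t)\sin x,\qquad m(t):=\frac1{2\pi}\int_0^\pi|\omega(y,t)|\sin y\ud y .
\]
With $\ell(t)=a\int_0^tm\ud s$, the flow equation gives $\tan\frac{\phi(X,t)}2\ge e^{\ell(t)}\tan\frac X2$. The label $X_t$ defined by $\phi(X_t,t)=\frac\pi2$ thus satisfies
\[
X_t\le\min\{\tfrac\pi2,\,2e^{-\ell(t)}\}.
\]

\runinhead{Step 2: The driver.}
Let $\kappa=1-a\alpha>0$. By \eqref{eq:transport}, $|\omega\circ\phi|^{-a}\p_X\phi=|\omega_0|^{-a}$, and so
\[
\int_0^{\pi/2}|\omega(x,t)|^{-a}\ud x=\int_0^{X_t}|\omega_0|^{-a}\ud X\le Ce^{-\kappa\ell(t)} .
\]
Jensen's inequality for the convex function $s\mapsto s^{-1/a}$ yields
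\[
m(t)\ge c\int_{\pi/4}^{\pi/2}|\omega|\ud x\ge c\Big(\int_{\pi/4}^{\pi/2}|\omega|^{-a}\ud x\Big)^{-1/a}\ge c\,e^{\kappa\ell(t)/a}.
\]
Here $c,C>0$ depend only on $a,\alpha,c_0$. Since $\dot\ell=am$, we get $\frac{\ud}{\ud t}e^{-\kappa\ell/a}\le-c\kappa$. This function is positive on $[0,T^*)$, so $T^*<\infty$.
\end{proof}

\section{A Weighted Inequality at the Minimum of the Primitive}\label{sec:weighted}

In this section $\Omega$ is a bounded function in $C^{1,\alpha}(\R)$, not necessarily periodic. We define $\tilde v$ by
\begin{equation}\label{eq:vtilde}
\tilde v(0)=0,\qquad\tilde v'(x)=\Lambda\Omega(0)-\Lambda\Omega(x).
\end{equation}
By \eqref{eq:strain}, this is the velocity with its first-order Taylor polynomial at $0$ removed. For $0<\beta<1$ we set $b=a(1+\beta)$ and
\begin{equation}\label{eq:B}
B_\beta[\Omega]=\int_\R\Omega'(x)\,\frac{\sgn x}{|x|^{1+\beta}}\Big((1+a)\tilde v'(x)-b\,\frac{\tilde v(x)}x\Big)\ud x .
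\end{equation}

\begin{lemma}[Sign of the nonlinear remainder]\label{lem:B}
Let $0<\beta<\alpha<1$, $a>0$ and $a\beta\le1$. If $\Omega\in C^{1,\alpha}(\R)$ satisfies $\Omega\ge0$ and $\Omega(0)=0$, then $B_\beta[\Omega]\le0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
\runinhead{Step 1: Reduction to test functions.}
The hypotheses imply $\Omega'(0)=0$, so $|\Omega'(x)|\le C|x|^\alpha$ and $|\Omega(x)|\le C|x|^{1+\alpha}$. We cut $\Omega$ off smoothly to $\frac1n\le|x|\le n$ and mollify at scale $\frac1{2n}$. This gives nonnegative functions $\Omega_n\in C_c^\infty(\R\setminus\{0\})$ that are bounded in $C^{1,\alpha}(\R)$ and converge to $\Omega$ locally in $C^1$.

By \eqref{eq:Lambda} and dominated convergence, $\Lambda\Omega_n\to\Lambda\Omega$ pointwise and boundedly. The same is then true of $\tilde v_n'$ and $\tilde v_n/x$. Also $|\Omega_n'(x)|\le C\min\{|x|^\alpha,1\}$, which is integrable against $|x|^{-1-\beta}$. Hence $B_\beta[\Omega_n]\to B_\beta[\Omega]$, and we may assume $\Omega\in C_c^\infty(\R\setminus\{0\})$.

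For such $\Omega$, the identity $\frac1{x-y}+\frac1y+\frac x{y^2}=\frac{x^2}{y^2(x-y)}$ gives
\[
\tilde v(x)=-\frac{x^2}\pi\pv\int_\R\frac{\Omega(y)}{y^2(x-y)}\ud y .
\]
Replacing $\Omega(x)$ by $\Omega(-x)$ replaces $\tilde v(x)$ by $-\tilde v(-x)$ and exchanges the contributions of the two half-lines to \eqref{eq:B}. It is therefore enough to show that the integral over $x>0$ is nonpositive. There we write $\tilde v=\tilde v_1+\tilde v_2$, with
\[
\tilde v_1(x)=-\frac{x^2}\pi\pv\int_0^\infty\frac{\Omega(y)}{y^2(x-y)}\ud y,\qquad
\tilde v_2(x)=-\frac{x^2}\pi\int_0^\infty\frac{\Omega(-y)}{y^2(x+y)}\ud y .
\]

\runinhead{Step 2: Interaction of a half-line with itself.}
Let $\sigma=1+\frac\beta2\in(1,2)$ and $s=\sigma+i\lambda$. Fourier inversion in $\log x$ gives
\[
\Omega(x)=\int_\R g(\lambda)\,x^s\ud\lambda\qquad(x>0),
\]
with $g$ a Schwartz function. The classical formula $\pv\int_0^\infty\frac{\tau^{\nu-1}}{1-\tau}\ud\tau=\pi\cot\pi\nu$, valid for $0<\operatorname{Re}\nu<1$, applies with $\nu=s-1$. It shows that
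\[
\tilde v_1(x)=-\int_\R\cot(\pi s)\,g(\lambda)\,x^s\ud\lambda .
\]
Since $2\sigma-3-\beta=-1$, Plancherel's theorem in $\log x$ gives
\begin{equation}\label{eq:mellin}
\int_0^\infty\frac{\Omega'}{x^{1+\beta}}\Big((1+a)\tilde v_1'-b\,\frac{\tilde v_1}x\Big)\ud x
=-2\pi\int_\R M(\lambda)\,|g(\lambda)|^2\ud\lambda,
\end{equation}
where $M(\lambda)=\operatorname{Re}\big[\bar s\,((1+a)s-b)\cot\pi s\big]$. We have
\[
\bar s\,((1+a)s-b)=(1+a)|s|^2-b\sigma+ib\lambda,\qquad
\cot\pi s=\frac{\sin\pi\beta-i\sinh2\pi\lambda}{\cosh2\pi\lambda-\cos\pi\beta}.
\]
Consequently,
\[
M(\lambda)=\frac{\big((1+a)|s|^2-b\sigma\big)\sin\pi\beta+b\lambda\sinh2\pi\lambda}{\cosh2\pi\lambda-\cos\pi\beta}.
\]
This is positive, because
\[
(1+a)|s|^2-b\sigma\ge\sigma\big((1+a)\sigma-b\big)=\sigma\big(1+\tfrac\beta2-\tfrac{a\beta}2\big)>0 .
\]
So \eqref{eq:mellin} is nonpositive. This step does not use the sign of $\Omega$.

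\runinhead{Step 3: Interaction between the half-lines.}
Using $b=a(1+\beta)$, a direct computation gives
\[
(1+a)\,\p_x\frac{x^2}{x+y}-\frac{b\,x}{x+y}=(1+a)\frac{xy}{(x+y)^2}+(1-a\beta)\frac x{x+y}.
\]
Therefore
\begin{align*}
\psi(x)&:=\frac1{x^{1+\beta}}\Big((1+a)\tilde v_2'-b\,\frac{\tilde v_2}x\Big)\\
&=-\frac1\pi\int_0^\infty\frac{\Omega(-y)}{y^2}\Big(\frac{(1+a)\,y}{x^\beta(x+y)^2}+\frac{1-a\beta}{x^\beta(x+y)}\Big)\ud y .
\end{align*}
Both terms in the last parentheses are nonincreasing in $x$, since $a\beta\le1$. As $\Omega(-y)\ge0$, the function $\psi$ is nondecreasing on $(0,\infty)$. As $\Omega(x)\ge0$, we conclude that
\[
\int_0^\infty\Omega'\psi\ud x=-\int_0^\infty\Omega\,\psi'\ud x\le0 .
\]
Adding this to \eqref{eq:mellin} completes the proof.
\end{proof}

\section{Global Regularity at and Above the Threshold}\label{sec:global}

\subsection{The clock at a minimum does not collapse}

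\begin{proposition}\label{prop:nocollapse}
Let $0<\alpha\le1$ and $a\alpha\ge1$, and let $\omega_0\in C^{0,\alpha}(\T)$ have mean zero. Suppose that $\phi(X_0,t)$ is a global minimum point of $\Omega(\cdot,t)$ for every $t<T^*$. Then, on $[0,T^*)$,
\[
0\le W(X_0,t)\le
\begin{cases}
C&\text{if }a\alpha>1,\\
Ce^{Ct}&\text{if }a\alpha=1,
\end{cases}
\]
where $C$ depends only on $a$, $\alpha$ and $\|\omega_0\|_{C^{0,\alpha}}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:nocollapse}]
\runinhead{Step 1: The moving frame.}
We translate $x$ so that $\phi(X_0,t)$ is the origin, and regard all functions as periodic on $\R$. We normalize $\Omega(0,t)=0$, so that $\Omega\ge0$ and $\omega(0,t)=0$. Let $W(t)=W(X_0,t)$ and $v=u-u(0,t)$. By \eqref{eq:strain} and \eqref{eq:vtilde}, $v=Wx+\tilde v$. Equation \eqref{eq:osw-a} becomes
\begin{equation}\label{eq:moving}
\p_t\omega+a\,\p_x(v\omega)=(1+a)\,\omega\,\p_xv .
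\end{equation}
Fix $0<\beta<\alpha$ with $a\beta\le1$, and choose $\gamma\in(\beta,\alpha)$. Locally uniformly in time, $\Omega$ is bounded in $C^{1,\gamma}$ and $|\omega(x,t)|\le C|x|^\gamma$. With $K(x)=\sgn(x)|x|^{-1-\beta}$, we define
\[
Q_\beta(t)=\int_\R K\,\p_x\Omega\ud x=(1+\beta)\int_\R\frac{\Omega}{|x|^{2+\beta}}\ud x\ge0 .
\]
Both integrals converge absolutely. Since $\omega_0(X_0)=0$,
\begin{equation}\label{eq:Q0}
Q_\beta(0)\le\frac{2[\omega_0]_{C^{0,\alpha}}}{\alpha-\beta}+\frac{2\|\omega_0\|_{L^\infty}}\beta .
\end{equation}

\runinhead{Step 2: The moment controls the driver.}
For $|y|\le\pi$ we have
\[
\sum_{n\in\mathbb Z}\frac1{(y+2\pi n)^2}=\frac1{4\sin^2\frac y2}\le\frac{\pi^2}{4y^2}.
\]
By \eqref{eq:strain}, periodicity, and $\Omega\ge0$,
\begin{equation}\label{eq:WQ}
0\le W=\frac1\pi\int_\R\frac\Omega{y^2}\ud y\le\frac\pi4\int_{-\pi}^\pi\frac\Omega{y^2}\ud y\le\frac{\pi^{1+\beta}}4\,Q_\beta\le3Q_\beta .
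\end{equation}

\runinhead{Step 3: Evolution of the moment.}
We test \eqref{eq:moving} against $K$, cut off smoothly to $\delta\le|x|\le\delta^{-1}$. Since $|v|\le C\min\{|x|,1\}$, the terms in which the cutoff is differentiated are $O(\delta^{\gamma-\beta}+\delta^{1+\beta})$. We let $\delta\to0$ and use $K'=-(1+\beta)K/x$. This shows that $Q_\beta$ is locally Lipschitz in time, with
\[
\dot Q_\beta=\int_\R K\,\p_x\Omega\,\Big((1+a)\p_xv-b\,\frac vx\Big)\ud x=(1-a\beta)\,WQ_\beta+B_\beta[\Omega].
\]
By Lemma~\ref{lem:B}, applied with the exponent $\gamma$, the last term is nonpositive. Let
\[
L(t)=\int_0^tW\ud s=-2\log J(X_0,t)\ge0 .
\]
Gronwall's inequality and \eqref{eq:WQ} give
\begin{equation}\label{eq:clocklaw}
\dot L(t)\le3\,Q_\beta(0)\,e^{(1-a\beta)L(t)} .
\end{equation}

\runinhead{Step 4: Choice of the exponent.}
If $a\alpha>1$, we take $\beta=1/a$. Then \eqref{eq:Q0} and \eqref{eq:clocklaw} give $W=\dot L\le C$.

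If $a\alpha=1$, we take $\beta=(1-\varepsilon)\alpha$ with $0<\varepsilon\le\frac12$. We obtain $\dot L(t)\le C\varepsilon^{-1}e^{\varepsilon L(t)}$, with $C$ independent of $\varepsilon$. This holds for all such $\varepsilon$ at every time, so at time $t$ we may choose $\varepsilon=(2+L(t))^{-1}$. Thus $\dot L\le C(2+L)$, and $W=\dot L\le Ce^{Ct}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:global}}

We may assume $\omega_0\not\equiv0$. Let $Z$ be the component of $\{\omega_0=0\}$ that contains the expanding zeros. It is a point or a closed arc.

Fix $t<T^*$, and let $\phi(X,t)$ be a global minimum point of $\Omega(\cdot,t)$. By Lemma~\ref{lem:min} and \eqref{eq:transport}, we have $\omega_0(X)=0$ and $W(X,t)>0$. Lemma~\ref{lem:convex}(a) gives $H\omega_0(X)=W(X,0)>0$. So $X$ is an expanding zero of $\omega_0$, and $X\in Z$. Since $\omega(\cdot,t)$ vanishes on the connected set $\phi(Z,t)$, the function $\Omega(\cdot,t)$ is constant there. Every point of $\phi(Z,t)$ is therefore a global minimum point.

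Proposition~\ref{prop:nocollapse} thus applies to every $X_0\in Z$. If $T^*$ were finite, $W(X_0,\cdot)$ would be bounded on $[0,T^*)$ for every expanding zero $X_0$. This contradicts Proposition~\ref{prop:collapse}, so $T^*=\infty$.

Finally, suppose that $\omega_0$ has exactly two zeros. They must be the minimum and maximum points of $\Omega(\cdot,0)$. By Lemma~\ref{lem:min}, only the first is expanding, so \eqref{eq:H} holds. \qed

\subsection{Proof of Corollary~\ref{cor:sharp}}

In part (a), the solution blows up for $a\le0$ by Remark~\ref{rem:negative}, and for $0<a<1$ by Theorem~\ref{thm:blowup}. It is global for $a\ge1$ by Theorem~\ref{thm:global} with $\alpha=1$.

The datum in part (b) lies in $C^{0,\alpha}$, has exactly two zeros, and satisfies $|\omega_0(X)|\ge(2X/\pi)^\alpha$ on $(0,\frac\pi2]$. The claim follows from Theorems~\ref{thm:global} and~\ref{thm:cusp}. \qed

\begin{remark}[The role of the circle]
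Lemma~\ref{lem:B} is an inequality on the line. The finite length of the domain enters the proof of Proposition~\ref{prop:nocollapse} through \eqref{eq:WQ}. That estimate fails for nonperiodic solutions whose support spreads to infinity, in agreement with the singularities of \cite{CHH,HQWW} at $a=1$.
\end{remark}

\begin{remark}[What remains open]
Theorem~\ref{thm:global} can be applied from any starting time. Hence a smooth mean-zero solution that blows up for some $a\ge1$ must have at least two separated expanding zeros at every time before $T^*$. The minimum of $\Omega$ may then pass from one of them to another. Step~3 in the proof of Lemma~\ref{lem:B} gives no sign at a zero that is not a global minimum, and our argument does not decide this case.
\end{remark}

\end{document}
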